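\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\hJ}{\widehat J}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title{Linearization and Approximation of the\\ Variational Spectrum of the Graph $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The variational eigenvalues of the graph $p$-Laplacian are defined by a topological min-max, which gives no indication of how to compute them. We show that for $p\ge2$ the $k$-th variational eigenvalue equals, up to a factor depending only on $p$, the largest $k$-th eigenvalue in an explicit family of linear Schr\"odinger operators. We also give a deterministic polynomial-time algorithm that approximates it within such a factor. Both results hold for every weighted graph and every $k$, with no shift of the index. In particular, the genus, cohomological and spherical min-max sequences are uniformly comparable. For $p>2$ we show that the factor cannot be brought arbitrarily close to one unless $\mathrm P=\mathrm{NP}$. For $p<2$, finding a second eigenvector within any constant factor is hard under the Small-Set Expansion Hypothesis.
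\end{abstract}

\section{Introduction and motivation}

The graph $p$-Laplacian is the basic example of an eigenvalue problem for a pair of convex homogeneous functions. Its variational eigenvalues $\lambda_1\le\dots\le\lambda_n$ are tied to Cheeger constants when $p$ is close to one and to packing radii when $p$ is large, and they are used in clustering and learning on graphs \cite{BH,DTZ,TH}.

For $p\ne2$ these numbers are hard to get hold of. They are defined by a minimization over all symmetric sets of a given genus, and there can be exponentially many other eigenvalues \cite{Col}. The difficulty of computing or approximating them is the motivation given by Tudisco and Zhang for their spectral duality theory \cite{TZ}, which replaces an eigenvalue problem by equivalent dual ones. The survey \cite{DTZ} stresses the same difficulty, especially for higher eigenvalues, and also raises the question of how the different min-max constructions are related.

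In this paper we answer both questions for $p\ge2$, up to a factor that depends only on $p$. To edge lengths $\ell_{ij}\in[0,1]$ we attach the quadratic form
\begin{equation}\label{eq:H}
H_\ell(x)=\sum_{ij\in E}w_{ij}\Big(\ell_{ij}^{\,p-2}(x_i-x_j)^2-\ell_{ij}^{\,p}(x_i^2+x_j^2)\Big).
\end{equation}
We prove that $\lambda_k$ is comparable to the maximum over $\ell$ of the $k$-th eigenvalue of $H_\ell$, and that this value can be approximated in polynomial time. The constants do not depend on the graph, on its weights, or on $k$. Norm duality enters at a key step, where it turns a linear subspace of the dual problem into a curved sphere of test functions for the primal one.

The closest earlier work is that of Deidda, Segala and Putti \cite{DSP}, who describe $p$-Laplacian eigenpairs for $p>2$ as saddle points of functions built from reweighted linear Laplacians. Their methods and the other iterations reviewed in \cite{DTZ} do not come with an approximation guarantee for $\lambda_k$ when $k\ge2$. Comparison with the linear eigenvalues $\lambda_k^{(2)}$, as in Matou\v sek's extrapolation \cite{Mat} and Zhang's monotonicity theorem \cite{Zh}, gives $c_p(\lambda_k^{(2)})^{p/2}\le\lambda_k\le C_p\lambda_k^{(2)}$ for the normalized operator. The two sides can differ by a power of the number of vertices. Cheeger and isocapacitary inequalities \cite{TH,Iso} compare $\lambda_k$ with optimization problems over $k$ disjoint sets. Already for $p=2$, such comparisons must lose a factor that grows with $k$ \cite{LOT,LRTV}. To our knowledge, no constant-factor approximation for $2<p<\infty$ was known even for $k=2$.

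We borrow several tools: the Mazur map as used in \cite{Mat}, localization of a radially projected embedding from \cite{LOT}, Maz'ya's truncation method \cite{Maz}, and the low $M^*$-estimate \cite{Mil,PT}. The repeated trimming of a cluster is in the spirit of expander decompositions \cite{KVV,OT}.

Section \ref{sec:spec} introduces the eigenvalues and two elementary constructions of test functions. Section \ref{sec:relax} develops a convex relaxation of the $p$-energy and the duality step. The main theorem is stated and proved in Section \ref{sec:main}. Section \ref{sec:hard} contains the hardness results, and Section \ref{sec:app} gives some consequences.

\subsection{Notation}
Throughout, $G=(V,E,w,\mu)$ is a finite graph with positive edge weights $w_{ij}$ and positive vertex weights $\mu_i$. For $U\subset V$, we write $\R^U$ for the functions on $V$ that vanish outside $U$. The Euclidean norm is $|\cdot|$. For $F:V\to\R^m$ we set
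\[
J(F)=\sum_{ij\in E}w_{ij}|F_i-F_j|^p,\qquad \|F\|_p^p=\sum_i\mu_i|F_i|^p,\qquad r(F)=\frac{J(F)}{\|F\|_p^p}.
\]
A subscript $B$, as in $J_B$ or $\|\cdot\|_{p,B}$, refers to the subgraph induced on $B\subset V$. In Sections \ref{sec:relax}, \ref{sec:main} and \ref{sec:app} we assume $p\ge2$, and $a\lesssim b$ means $a\le p^{Cp}\,b$ for an absolute constant $C$. We write $a\approx b$ if $a\lesssim b\lesssim a$. In algorithmic statements $p$ is a fixed rational number and the weights are rationals given in binary. Numerical precision is discussed once, at the end of Section \ref{sec:main}.

\section{The graph $p$-Laplacian and its variational spectrum}\label{sec:spec}

Let $(\Delta_pu)_i=\sum_jw_{ij}|u_i-u_j|^{p-2}(u_i-u_j)$. Fix $\Omega\subset V$ and put $n=|\Omega|$. For $p>1$, the critical points of $r$ on $\R^\Omega$ solve $(\Delta_pu)_i=\lambda\mu_i|u_i|^{p-2}u_i$ on $\Omega$. The choice $\Omega=V$ gives the problem without boundary.

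\begin{definition}
For $1\le k\le n$, let
\[
\lambda_k=\inf_{\mathrm{genus}(S)\ge k}\ \max_{u\in S}r(u),\qquad
\lambda_k^S=\inf_h\ \max_{z\in\Sp^{k-1}}r(h(z)).
\]
Here $S$ ranges over compact symmetric subsets of $\R^\Omega\setminus\{0\}$, and $\mathrm{genus}(S)\ge k$ means that every odd continuous map $S\to\R^{k-1}$ has a zero. The map $h:\Sp^{k-1}\to\R^\Omega\setminus\{0\}$ ranges over odd continuous maps.
\end{definition}

The second sequence is that of Dr\'abek and Robinson \cite{DR}. By the Borsuk--Ulam theorem $\lambda_k\le\lambda_k^S$, and the eigenvalues defined by the cohomological index lie between the two.

\begin{definition}
For $p\ge2$, let $\Lambda_k$ be the maximum, over $\ell\in[0,1]^E$, of the $k$-th smallest eigenvalue of the form \eqref{eq:H} on $(\R^\Omega,\|\cdot\|_2)$. We use the convention $0^0=1$.
\end{definition}

Taking $\ell=0$ shows that $\Lambda_k\ge0$. For $p=2$ we have $\Lambda_k=\lambda_k$.

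We say that $U\subset V$ \emph{carries a $k$-family at level $t$} if there is an odd continuous $h:\Sp^{k-1}\to\R^U\setminus\{0\}$ with $r\circ h\le t$. The condition is empty for $k=0$. A single nonzero function with $r\le t$ gives a $1$-family. The next two lemmas hold for all $p\ge1$.

\begin{lemma}\label{lem:join}
If pairwise disjoint sets $U_a$ carry $k_a$-families at level $t$, then their union carries a $(\sum_ak_a)$-family at level $2^{p-1}t$.
\end{lemma}
\begin{proof}
Extend each map $h_a$ one-homogeneously to $\R^{k_a}$ and put $h((z_a)_a)=\sum_ah_a(z_a)$. The $p$-th powers of the norms add. Each edge meets at most two of the sets, so $J(h)\le2^{p-1}\sum_aJ(h_a)$.
\end{proof}

\begin{lemma}\label{lem:plateau}
Let $B\subset V$ and $\sigma>0$.
\begin{enumerate}
\item Let $v\ge0$ be a nonzero function on $B$ with $J_B(v)\le\sigma\|v\|_{p,B}^p$. One can compute $\xi:B\to[0,1]$ with $\supp\xi\subset\supp v$ such that $S=\{\xi=1\}$ is nonempty and
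\begin{equation}\label{eq:plateau}
\mu\{0<\xi<1\}\le\mu(S)/100,\qquad J_B(\xi)\le12\,(2400p)^p\,\sigma\,\mu(S).
\end{equation}
\item Let $u$ be nonconstant on $B$ with $J_B(u)\le\sigma\min_c\|u-c\|_{p,B}^p$. One can compute $\xi:B\to[0,1]$ with $S\neq\emptyset$ that satisfies \eqref{eq:plateau} and $\mu(\supp\xi)\le\mu(B)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\in\mathbb Z$ put $t_j=2^{j/p}$ and $v_j=\min\{1,(v-t_j)_+/(t_{j+1}-t_j)\}$. The $v_j$ are nondecreasing functions of $v$, we have $v=\sum_j(t_{j+1}-t_j)v_j$, and $t_{j+1}-t_j\ge t_j/(2p)$. Hence
\[
\sum_j2^jJ_B(v_j)\le(2p)^pJ_B(v),\quad
\sum_j2^j\mu(\supp v_j)\le2\|v\|_{p,B}^p,\quad
\sum_j2^j\mu\{v_j=1\}\ge\tfrac14\|v\|_{p,B}^p.
\]
So for some $j$ the number $m=\mu\{v_j=1\}$ is positive and
\[
\frac{J_B(v_j)}{(2p)^p\sigma}+\mu(\supp v_j)\le12m.
\]
For some $l\in\{0,\dots,1199\}$, the set $\{l<1200v_j<l+1\}$ has measure at most $m/100$. Take $\xi=\min\{1,(1200v_j-l)_+\}$.

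For point 2, let $c$ be a median of $u$. Since $J_B((u-c)_+)+J_B((u-c)_-)\le J_B(u)$, point 1 applies to one of these two parts.
\end{proof}

\section{A convex relaxation of the $p$-energy}\label{sec:relax}

The Mazur map $Ma=|a|^{2/p-1}a$ is an odd homeomorphism of $\R^m$. We apply it vertex by vertex, so that $\|MX\|_p^p=\|X\|_2^2$ for $X:V\to\R^m$. The dimension $m$ is arbitrary. Define
\[
e(a,b)=\frac{|a-b|^p}{(|a|^2+|b|^2)^{p/2-1}},\qquad e(0,0)=0,\qquad
\hJ(X)=\sum_{ij\in E}w_{ij}\,e(X_i,X_j).
\]
The function $(y,z)\mapsto y^{p/2}z^{1-p/2}$ is convex and one-homogeneous, hence subadditive. This uses $p\ge2$. It follows that $\hJ$ is a convex function of the Gram matrix $(\langle X_i,X_j\rangle)_{ij}$ and that $\hJ(X\oplus Y)\le\hJ(X)+\hJ(Y)$.

\begin{proposition}\label{pro:mazur}
We have $|Ma-Mb|^p\approx e(a,b)$. Consequently, $J(MX)\approx\hJ(X)$.
\end{proposition}
\begin{proof}
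By homogeneity assume $|a|=1$ and $|b|=t\le1$. Put $\alpha=2/p$, and let $c$ be the cosine of the angle between $a$ and $b$. Then
\[
|a-b|^2=(1-t)^2+2t(1-c),\qquad |Ma-Mb|^2=(1-t^\alpha)^2+2t^\alpha(1-c).
\]
Since $1-t^\alpha\ge\alpha(1-t)$ and $t^\alpha\ge t$, we get $|Ma-Mb|\ge\alpha|a-b|$. Also, $|Ma-Mb|\le|a-b|+t^\alpha-t\le2|a-b|$.
\end{proof}

We say that a linear space $Z$ of functions on $V$ \emph{has gap $t$} if $\hJ(X)\ge t\|X\|_2^2$ for every $X$ whose coordinate functions all belong to $Z$.

\begin{proposition}\label{pro:linear}
We have $\Lambda_k\lesssim\lambda_k$. If a subspace $Z\subset\R^\Omega$ of codimension less than $k$ has gap $t$, then $\Lambda_k\ge2^{-p/2}t$.
\end{proposition}
\begin{proof}
For an edge $ij$ put $m_{ij}=|X_i|^2+|X_j|^2$, and write $|X_i-X_j|^2=\kappa_{ij}m_{ij}$ with $\kappa_{ij}\in[0,2]$. Summing $H_\ell$ over the coordinates of $X$, we have
\[
\hJ(X)=\sum w_{ij}m_{ij}\kappa_{ij}^{p/2},\qquad
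H_\ell(X)=\sum w_{ij}m_{ij}\,\ell_{ij}^{p-2}(\kappa_{ij}-\ell_{ij}^2).
\]
Thus $H_\ell(X)\le\hJ(X)$ for every $\ell$, and $\ell_{ij}^2=\kappa_{ij}/2$ gives $H_\ell(X)=2^{-p/2}\hJ(X)$.

Let $\ell$ attain $\Lambda_k$. A set of genus at least $k$ contains a point $u$ such that $x=M^{-1}u$ is orthogonal to the first $k-1$ eigenvectors of $H_\ell$. Then $J(u)\gtrsim\hJ(x)\ge H_\ell(x)\ge\Lambda_k\|u\|_p^p$, which proves the first claim.

The second claim is clear for $p=2$. For $p>2$, the expression $H_\ell(X)$ is linear in the Gram matrix of $X$ and concave in the variables $\ell_{ij}^{p-2}\in[0,1]$. The Gram matrices of maps with coordinates in $Z$ and $\|X\|_2=1$ form a compact convex set. By the minimax theorem, a single $\ell$ satisfies $H_\ell(x)\ge2^{-p/2}t\|x\|_2^2$ for all $x\in Z$. The Courant--Fischer theorem finishes the proof.
\end{proof}

The relaxation gives a test for Poincar\'e inequalities. For $\emptyset\ne B\subset V$, let
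\[
\beta(B)=\min\Big\{\hJ_B(X):\ \sum_{i\in B}\mu_iX_i=0,\ \|X\|_{2,B}=1\Big\},
\]
with $\beta(B)=\infty$ if $|B|=1$. This is a convex program in the Gram matrix.

\begin{lemma}\label{lem:test}
Given $B$ and $s>0$, in polynomial time one can either certify that $\beta(B)\ge s$, or find a nonconstant $u:B\to\R$ with $J_B(u)\lesssim s\min_c\|u-c\|_{p,B}^p$.
\end{lemma}
\begin{proof}
Solving the program, we either certify $\beta(B)\ge s$ or find a feasible $X$ with $\hJ_B(X)\le2s$. In the second case put $F=MX$. For every vector $y$,
\[
\sum_{i\in B}\mu_i|X_i-y|^2=\sum_{i\in B}\mu_i(|X_i|^2+|y|^2)=1+|y|^2\mu(B).
\]
By subadditivity, $\sum_{i\in B}\mu_ie(X_i,y)\ge1$. Taking $y=X_j$ and using Proposition \ref{pro:mazur}, we obtain
\[
W(F):=\frac1{\mu(B)}\sum_{i,j\in B}\mu_i\mu_j|F_i-F_j|^p\gtrsim1,\qquad J_B(F)\lesssim s.
\]
Let $\varepsilon$ be a vector of $2\lceil p/2\rceil$-wise independent uniform signs. Such a distribution can be constructed with support of polynomial size \cite{ABI}. Jensen's inequality and Khintchine's inequality for the moment of order $2\lceil p/2\rceil$ give $|y|^p\le\mathbb E|\langle\varepsilon,y\rangle|^p\lesssim|y|^p$. Hence for some $\varepsilon$ in the support, the function $u=\langle\varepsilon,F\rangle$ has $W(u)>0$ and $J_B(u)\lesssim sW(u)$. Finally, $W(u)\le2^p\|u-c\|_{p,B}^p$ for every $c$.
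\end{proof}

\subsection{Families of test functions via norm duality}

Random projection controls the energy only on average, whereas an upper bound on $\lambda_k^S$ requires control on a whole sphere. We pass from one to the other through the dual norm.

We use the low $M^*$-estimate \cite{Mil,PT} in the following form. There is an absolute constant $C$ such that, if a norm $f$ on $\R^L$ has mean at most $1$ on $\Sp^{L-1}$, then its dual norm satisfies $|y|\le Cf^*(y)$ on some subspace of dimension $\lfloor L/2\rfloor$.

\begin{lemma}\label{lem:dual}
Let $a$ be a seminorm on $\R^L$, $L\ge2$, with mean at most $A>0$ on $\Sp^{L-1}$. There is an odd continuous map $\Sp^{\lfloor L/2\rfloor-1}\to\{z\in\Sp^{L-1}:a(z)\le2CA\}$.
\end{lemma}
\begin{proof}
The norm $f(z)=\frac12(a(z)^2/A^2+|z|^2)^{1/2}$ is strictly convex and has mean at most $1$. Let $Y$ be the subspace above. For a unit vector $y\in Y$, let $z(y)=\nabla f^*(y)$, the unique point with $f(z)=1$ and $\langle z,y\rangle=f^*(y)$. This map is odd and continuous, and $|z(y)|\ge f^*(y)\ge1/C$. Since $a(z(y))\le2A$, the map $z(y)/|z(y)|$ is as required.
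\end{proof}

The transfer by $\nabla f^*$ is the mechanism behind the spectral duality theorem of \cite{TZ}, applied here to the pairs $(f,|\cdot|)$ and $(|\cdot|,f^*)$.

\section{Main results: linearization and approximation of the spectrum}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every $p\ge2$, with $C_p=p^{Cp}$.
\begin{itemize}
\item[P1.] For every weighted graph, every $\Omega\subset V$ and every $1\le k\le|\Omega|$,
\[
C_p^{-1}\Lambda_k\le\lambda_k\le\lambda_k^S\le C_p\Lambda_k .
\]
\item[P2.] For fixed rational $p$, a deterministic polynomial-time algorithm computes from $G$ and $\Omega$ numbers $t_1,\dots,t_{|\Omega|}$ such that $C_p^{-1}t_k\le\lambda_k\le\lambda_k^S\le C_pt_k$ for all $k$.
\end{itemize}
\end{theorem}

The eigenvalues of the one-homogeneous pair $(J^{1/p},\|\cdot\|_p)$ are $\lambda_k^{1/p}$, so for them the factor is polynomial in $p$. Both points follow from a counting statement.

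\begin{proposition}\label{pro:count}
For every $\tau>0$ there is an integer $N(\tau)\ge0$ such that
\begin{enumerate}
\item $\Omega$ carries an $N(\tau)$-family at a level $\lesssim\tau$;
\item some subspace of $\R^\Omega$ of codimension at most $N(\tau)$ has a gap $\gtrsim\tau$.
\end{enumerate}
Such an integer can be computed in polynomial time.
\end{proposition}

The difficulty is to have the same integer in both statements. A convex program gives the count only up to a constant factor. To remove this loss, we first extract isolated clusters, called islands, each of which contributes exactly one to both statements. When no further island is found, the remaining test functions can be multiplied in number by a large constant, and this absorbs the loss. We divide the proof into four lemmas, starting with the convex program.

\begin{lemma}\label{lem:frame}
Let $U\subset V$ and $\tau>0$. In polynomial time one can find $X$, vanishing outside $U$, such that with $D=\|X\|_2^2$,
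\begin{equation}\label{eq:frame}
\sum_i\mu_i\langle X_i,y\rangle^2\le|y|^2\quad\text{for all }y,\qquad \hJ(X)\le2\tau D,
\end{equation}
and some subspace of $\R^U$ of codimension at most $\lfloor2D\rfloor$ has gap $\tau$.
\end{lemma}
\begin{proof}
Let $T_X=\sum_cx^c\otimes x^c$ be the operator on $(\R^U,\|\cdot\|_2)$ formed from the coordinate functions $x^c$ of $X$. Its trace is $D$, and the first condition in \eqref{eq:frame} says $T_X\preceq I$. Under this constraint, maximize
\[
\Phi(X)=\|X\|_2^2-\hJ(X)/(2\tau),
\]
which is concave in the Gram matrix. Take a feasible $X$ with $\Phi(X)\ge0$ and $\Phi(X)\ge\max\Phi-1/8$. Then \eqref{eq:frame} holds.

Let $Z$ be spanned by the eigenvectors of $T_X$ with eigenvalue at most $1/2$. Its codimension is at most $\lfloor2D\rfloor$. If $Y$ has coordinates in $Z$ and $\|Y\|_2^2=1/2$, then $X\oplus Y$ is feasible. By subadditivity,
\[
\tfrac18\ge\Phi(X\oplus Y)-\Phi(X)\ge\tfrac12-\hJ(Y)/(2\tau).
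\]
Hence $\hJ(Y)\ge3\tau/4\ge\tau\|Y\|_2^2$.
\end{proof}

Next we turn $X$ into test functions. For vertices where $X$ does not vanish, put $\theta_i=X_i/|X_i|$ and $c_{ij}=\langle\theta_i,\theta_j\rangle^2$. For each such vertex $a$, define
\begin{equation}\label{eq:cap}
\psi_a(i)=|X_i|^{2/p}\,(c_{ai}-0.9)_+ ,
\end{equation}
with $\psi_a(i)=0$ when $X_i=0$.

\begin{lemma}\label{lem:dich}
There is a constant $1\le C_0\lesssim1$ with the following property. If $X$ vanishes outside $U$ and satisfies \eqref{eq:frame}, then at least one of the following holds.
\begin{enumerate}
\item At least $D/800$ of the functions $\psi_a$ have pairwise disjoint supports and satisfy $r(\psi_a)\le C_0\tau$.
\item The set $U$ carries a $\lfloor2D\rfloor$-family at level $C_0\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $D\ge1/2$, since otherwise point 2 is empty. Put $F=MX$, so that $J(F)\lesssim\tau D$. Let $\nu_i=\mu_i|X_i|^2$. Then $\nu$ has total mass $D$, and by \eqref{eq:frame},
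\begin{equation}\label{eq:bessel}
\sum_j\nu_jc_{ij}\le1\quad\text{for all }i\in\supp X.
\end{equation}
Let $\gamma=1/200$. Call $i\in\supp X$ \emph{heavy} if $\nu\{j:c_{ij}\ge0.99\}\ge\gamma$.

\smallskip\noindent\emph{Case 1: the heavy vertices have $\nu$-measure at least $\gamma D$.}
Choose a maximal set $\mathcal N$ of heavy vertices with $c_{ab}<1/2$ for distinct $a,b\in\mathcal N$. The sets $\{j:c_{aj}\ge1/2\}$, $a\in\mathcal N$, cover the heavy vertices, and each has $\nu$-measure at most $2$ by \eqref{eq:bessel}. So $|\mathcal N|\ge\gamma D/2$.

The functions $\psi_a$, $a\in\mathcal N$, have disjoint supports, because $2\arccos\sqrt{0.9}<\pi/4$. Each has $\|\psi_a\|_p^p\ge0.09^p\gamma$. Moreover, $\psi_a$ is the composition of $F$ with the $2$-Lipschitz function $y\mapsto|y|(\langle\theta_a,y/|y|\rangle^2-0.9)_+$. Each edge meets at most two of the supports, so
\[
\sum_{a\in\mathcal N}J(\psi_a)\le2^{p+1}J(F)\lesssim\tau D.
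\]
Thus at least half of these functions have $r(\psi_a)\lesssim\tau$, and point 1 holds.

\smallskip\noindent\emph{Case 2: the heavy vertices have $\nu$-measure less than $\gamma D$.}
Fix an absolute integer $q$ with $0.99^{q-1}\le\gamma$. Put $\Theta_i=\theta_i^{\otimes q}$ and $\Sigma=\sum_i\nu_i\Theta_i\Theta_i^\top$. By \eqref{eq:bessel}, the sum $\sum_j\nu_jc_{ij}^q$ is at most $1$ for every $i$, and at most $2\gamma$ when $i$ is not heavy. Therefore
\[
\tr\Sigma=D,\qquad \tr\Sigma^2=\sum_{i,j}\nu_i\nu_jc_{ij}^q\le3\gamma D.
\]
So the eigenvalues of $\Sigma$ not exceeding $6\gamma$ have sum at least $D/2$. Group them greedily into disjoint blocks $I_1,\dots,I_L$, each with sum in $[6\gamma,12\gamma]$, leaving a remainder smaller than $6\gamma$. Then
\[
L\ge\frac{D/2-6\gamma}{12\gamma}\ge7D.
\]
Let $e_b$ be the corresponding orthonormal eigenvectors, and let $\varepsilon_b$ be independent random signs. For $z\in\R^L$ define
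\[
\zeta(z)=\sqrt L\sum_{l=1}^Lz_l\sum_{b\in I_l}\varepsilon_be_b,\qquad
u_z(i)=|F_i|\,\langle\Theta_i,\zeta(z)\rangle,
\]
with $u_z(i)=0$ when $X_i=0$. If $|z|=1$, then $\langle\zeta(z),\Sigma\zeta(z)\rangle\ge6\gamma L\ge D/5$. By Jensen's inequality,
\begin{equation}\label{eq:mass}
\|u_z\|_p^p=\sum_i\nu_i|\langle\Theta_i,\zeta(z)\rangle|^p\ge5^{-p/2}D\qquad\text{for every }z\in\Sp^{L-1}.
\end{equation}

Now take $z$ uniform on $\Sp^{L-1}$. Khintchine's and Minkowski's inequalities give
\[
\mathbb E|\langle y,\zeta(z)\rangle|^p\lesssim\mathbb E|\sqrt Lz_1|^p\,|y|^p\lesssim|y|^p\qquad\text{for every }y.
\]
The map $y\mapsto|y|(y/|y|)^{\otimes q}$ is $\sqrt q$-Lipschitz, so $\mathbb EJ(u_z)\lesssim J(F)\lesssim\tau D$. Fix signs for which the mean over $z$ obeys this bound. Apply Lemma \ref{lem:dual} to the seminorm $z\mapsto J(u_z)^{1/p}$, and compose the resulting map with $z\mapsto u_z$. By \eqref{eq:mass}, this is an $\lfloor L/2\rfloor$-family at a level $\lesssim\tau$. Since $\lfloor L/2\rfloor\ge\lfloor2D\rfloor$, point 2 holds.
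\end{proof}

In the first case we have too few functions, by an absolute factor. We try to split each of them. The obstruction to splitting is described by the next definition.

\begin{definition}
Let $s,K>0$. A function $\varphi:V\to[0,1]$ is an \emph{$(s,K)$-island} with \emph{core} $B=\{\varphi>1/2\}$ if
\begin{itemize}
\item[(I1)] $(\Delta_p\varphi)_i\le(K\mathbf 1_B(i)-s)\mu_i$ whenever $\varphi_i>1/4$;
\item[(I2)] $\beta(B)\ge s$;
\item[(I3)] some nonzero $u\in\R^B$ has $r(u)\le K$.
\end{itemize}
\end{definition}

These conditions persist when $K$ is increased. Condition (I3) gives one test function per island, and (I2) says that one linear constraint controls a function on the core. Condition (I1) will let us cut off all the islands at once, however much their supports overlap.

\begin{lemma}\label{lem:island}
There is a constant $1\le C_1\lesssim1$ with the following property. Let $\sigma\ge s>0$, and let $\psi\ge0$ be nonzero with $r(\psi)\le\sigma$. In polynomial time one can find either an $(s,C_1\sigma)$-island supported in $\supp\psi$, or two nonzero nonnegative functions with $r\le C_1\sigma$ and with disjoint supports contained in $\supp\psi$.
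\end{lemma}
\begin{proof}
Lemma \ref{lem:plateau}, applied to $\psi$ on the whole graph, gives $\varphi^0:V\to[0,1]$ supported in $\supp\psi$. With $A=\{\varphi^0=1\}$ and $m=\mu(A)>0$, we have $\mu(\supp\varphi^0)\le1.01m$ and $J(\varphi^0)\lesssim\sigma m$. Put
\[
P(\varphi)=\tfrac1pJ(\varphi)+2s\sum_i\mu_i\varphi_i .
\]
We start from $\varphi=\varphi^0$ and decrease $\varphi$ by the following two operations. The letter $B$ always denotes the current set $\{\varphi>1/2\}$, and $K$ is chosen below.

\begin{description}
\item[Relaxation.] Replace $\varphi$ by a minimizer of the convex function $P(\varphi')-K\sum_{i\in B}\mu_i\varphi'_i$ over $0\le\varphi'\le\varphi$. Repeat until a step leaves $B$ unchanged, and then go to trimming.
\item[Trimming.] Apply Lemma \ref{lem:test} to $B$. If it certifies $\beta(B)\ge s$, stop. Otherwise Lemma \ref{lem:plateau} gives $\xi:B\to[0,1]$ and $S=\{\xi=1\}\ne\emptyset$ with
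\[
\mu(S)\le\mu(B)/2,\qquad \mu\{0<\xi<1\}\le\mu(S)/100,\qquad J_B(\xi)\lesssim s\mu(S).
\]
On $B$, replace $\varphi$ by $\min\{\varphi,1-\xi/2\}$. This removes exactly $S$ from $B$. Return to relaxation.
\end{description}
We begin with relaxation, and we also stop as soon as $\mu(B)<0.9m$. Since $B$ only shrinks, there are $O(|V|)$ steps.

\smallskip\noindent\emph{Step 1: the energy stays bounded.}
A trimming increases the energy of the edges inside $B$ by at most $J_B(\xi)$. It does not increase the energy of an edge leaving $B$, because the values on $B$ stay at least $1/2$ and those outside are at most $1/2$. The sets $S$ are disjoint subsets of $\supp\varphi^0$. Hence $P(\varphi^0)$ and all the increases of $P$ due to trimming add up to at most $C_2\sigma m$, where $C_2\lesssim1$ does not depend on $K$.

A relaxation step $\varphi\mapsto\varphi'$ satisfies
\begin{equation}\label{eq:loss}
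0\le K\sum_{i\in B}\mu_i(\varphi_i-\varphi_i')\le P(\varphi)-P(\varphi').
\end{equation}
Thus $J(\varphi)\lesssim\sigma m$ throughout. Choose $K=1000C_2\sigma$. Then the losses $\sum_{i\in B}\mu_i(\varphi_i-\varphi'_i)$ of all the relaxation steps add up to at most $m/1000$.

\smallskip\noindent\emph{Step 2: a plateau survives.}
Call a vertex \emph{exceptional} if it lies in $\{0<\xi<1\}$ for some trimming, or if it loses more than $1/8$ in total in the relaxation steps that start while it is in $B$. The exceptional vertices have measure at most $0.0101m+0.008m<0.02m$.

Let $B'$ be the set $B$ just before the last update of $\varphi$, so that $\mu(B')\ge0.9m$. Let $S'$ be the removed set if that update was a trimming, and let $S'=\emptyset$ otherwise. Every non-exceptional vertex of $(A\cap B')\setminus S'$ ends with $\varphi\ge7/8$. Therefore, at termination,
\[
\mu\{\varphi\ge7/8\}\ge(0.9-0.01-0.505-0.02)\,m\ge m/3.
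\]
So $u_1=(\varphi-3/4)_+$ is nonzero, is supported in $B$, and has $r(u_1)\lesssim\sigma$.

\smallskip\noindent\emph{Step 3: the two outcomes.}
Suppose we stopped because $\mu(B)<0.9m$. Then $u_2=(\varphi^0-\varphi-1/4)_+$ is at least $1/4$ on $A\setminus B$, a set of measure more than $m/10$. So $r(u_2)\lesssim\sigma$. Since $\varphi<3/4$ on $\supp u_2$, the functions $u_1$ and $u_2$ are the required pair.

Suppose instead that we stopped with $\beta(B)\ge s$. Then (I2) holds, and $u_1$ gives (I3). The last relaxation left $B$ unchanged. Any positive coordinate of its minimizer can be decreased without violating the constraints, so
\begin{equation}\label{eq:kkt}
(\Delta_p\varphi)_i+2s\mu_i-K\mathbf 1_B(i)\mu_i\le0\qquad\text{whenever }\varphi_i>0.
\end{equation}
This gives (I1).
\end{proof}

The last lemma is a Caccioppoli inequality whose constant does not depend on the number of islands.

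\begin{lemma}\label{lem:cacc}
Let $\varphi^1,\dots,\varphi^b$ be $(s,K)$-islands, let $B$ be the union of their cores, and put $\chi=(\max_a\varphi^a-1/4)_+$. For every $u:V\to[0,\infty)$,
\[
\frac12\sum_{ij\in E}w_{ij}|\chi_i-\chi_j|^p\max\{u_i,u_j\}^p+s\sum_i\mu_i\chi_iu_i^p\le(2p)^pJ(u)+K\|u\|_{p,B}^p .
\]
\end{lemma}
\begin{proof}
If $\chi_i>0$, then for some $a$ we have $\chi\ge\varphi^a-1/4$ with equality at $i$. Hence
\[
(\Delta_p\chi)_i\le(\Delta_p\varphi^a)_i\le(K\mathbf 1_B(i)-s)\mu_i.
\]
Multiply by $\chi_iu_i^p$ and sum. Orienting each edge so that $\delta_{ij}=\chi_i-\chi_j\ge0$, we get
\[
\sum_{ij\in E}w_{ij}\delta_{ij}^{p-1}(\chi_iu_i^p-\chi_ju_j^p)+s\sum_i\mu_i\chi_iu_i^p\le K\|u\|_{p,B}^p .
\]
Put $\bar u=\max\{u_i,u_j\}$. Since $0\le\chi\le1$, we have $\chi_iu_i^p-\chi_ju_j^p\ge\delta_{ij}\bar u^p-p\bar u^{p-1}|u_i-u_j|$. The claim follows from the inequality $px^{p-1}y\le x^p/2+(2p)^py^p$, used with $x=\delta_{ij}\bar u$ and $y=|u_i-u_j|$.
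\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:count}]
Put $s=2C_0\tau$ and $K=C_1^{11}s$. Start with $U=\Omega$ and repeat the following round.

Compute $X$ for $U$ by Lemma \ref{lem:frame}. For every function $\psi_a$ in \eqref{eq:cap} with $r(\psi_a)\le s$, apply Lemma \ref{lem:island} with $\sigma=s$. Apply it again to the two resulting functions with $\sigma=C_1s$, and continue to depth $11$. If any application returns an island, record it, remove its core from $U$, and start a new round. If none does, stop.

Each recorded function is an $(s,K)$-island whose core is a nonempty subset of the current $U$. So there are at most $n+1$ rounds. Let $B_1,\dots,B_b$ be the recorded cores. Together with the final $U$, they partition $\Omega$. Let $D$ come from the final round, and set
\[
d=\lfloor2D\rfloor,\qquad N(\tau)=b+d.
\]

\smallskip\noindent\emph{Point 1.}
We claim that $U$ carries a $d$-family at a level $\lesssim\tau$. This is immediate in the second case of Lemma \ref{lem:dich}. In the first case, each of at least $D/800$ disjointly supported functions $\psi_a$ was split in the final round into $2^{11}$ disjointly supported functions with $r\le K$. Since $2^{11}D/800\ge d$, the claim follows from Lemma \ref{lem:join}. By (I3), each core carries a $1$-family at level $K$. One more application of Lemma \ref{lem:join} proves point 1.

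\smallskip\noindent\emph{Point 2.}
Let $\chi$ and $B$ be as in Lemma \ref{lem:cacc}, with $\chi=0$ if $b=0$. The function $\eta=(1-4\chi)_+$ vanishes on $B$. Let $Z_U\subset\R^U$ be the subspace with gap $\tau$ from the final round, and define
\[
Z=\Big\{x\in\R^\Omega:\ \eta^{p/2}x\in Z_U\ \text{ and }\ \sum_{i\in B_a}\mu_ix_i=0\ \text{ for }a=1,\dots,b\Big\}.
\]
Its codimension is at most $b+d$. Let $Y$ have coordinates in $Z$, and put $F=MY$. The cores are disjoint, so (I2) gives $s\|F\|_{p,B}^p\le\hJ(Y)$. Also $J(|F|)\le J(F)\lesssim\hJ(Y)$ and $K\lesssim s$. Lemma \ref{lem:cacc} with $u=|F|$ therefore yields
\begin{equation}\label{eq:cut}
\sum_{ij\in E}w_{ij}|\chi_i-\chi_j|^p\max\{|F_i|,|F_j|\}^p+s\sum_i\mu_i\chi_i|F_i|^p\lesssim\hJ(Y).
\end{equation}
Since $|\eta_iF_i-\eta_jF_j|\le|F_i-F_j|+4|\chi_i-\chi_j|\,|F_j|$, it follows that $J(\eta F)\lesssim\hJ(Y)$. We have $\eta F=M(\eta^{p/2}Y)$, so the gap of $Z_U$ gives
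\[
\tau\|\eta F\|_p^p\le\hJ(\eta^{p/2}Y)\lesssim J(\eta F)\lesssim\hJ(Y).
\]
Finally, $1\le2^p\eta^p+8\chi$ at every vertex, and $s\ge\tau$. Together with \eqref{eq:cut}, this gives $\tau\|Y\|_2^2=\tau\|F\|_p^p\lesssim\hJ(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} point P1]
The existence statements above hold for all real $p\ge2$ and all real weights. By Proposition \ref{pro:linear}, it remains to show that $\lambda_k^S\lesssim\Lambda_k$. By Propositions \ref{pro:linear} and \ref{pro:count}, there is $c\gtrsim1$ such that $N(\tau)<k$ implies $\Lambda_k\ge c\tau$. So every $\tau>\Lambda_k/c$ has $N(\tau)\ge k$, and hence $\lambda_k^S\lesssim\tau$. Let $\tau$ decrease to $\Lambda_k/c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} point P2]
Let $k_0$ be the number of connected components of $G$ contained in $\Omega$. For $k\le k_0$ we have $\lambda_k^S=0$, and we output $t_k=0$. For $k>k_0$, every set of genus at least $k$ contains a function with a zero in each component. Estimating along a path gives
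\[
\frac{|V|^{1-p}\min_{ij}w_{ij}}{\mu(V)}\le\lambda_k\le\frac{2^p\sum_{ij}w_{ij}}{\min_i\mu_i}.
\]
Hence $N(\tau)<k$ for $\tau$ a constant factor below this interval, and $N(\tau)\ge k$ for $\tau$ a constant factor above it. Scanning polynomially many powers of two, we find $\tau$ with $N(\tau)<k\le N(2\tau)$. No monotonicity of $N$ is needed. Then $\tau\lesssim\Lambda_k\lesssim\lambda_k\le\lambda_k^S\lesssim\tau$, and we output $t_k=\tau$.

It remains to discuss precision. Each optimization problem above is convex, with a Lipschitz objective on an explicit box or a bounded set of Gram matrices. The ellipsoid method solves it to additive error $\delta$ in time polynomial in the input size and $\log(1/\delta)$ \cite{GLS}. Lemmas \ref{lem:test} and \ref{lem:frame} already allow such errors. The test $r(\psi_a)\le s$ only needs to accept when $r(\psi_a)\le s/2$ and to reject when $r(\psi_a)>s$.

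In Lemma \ref{lem:island} we keep $\varphi$ on a fixed dyadic grid and solve each relaxation to error $\delta$. This adds $\delta$ to the right side of \eqref{eq:loss}, which is absorbed in $C_2$. Condition (I1) is weaker than \eqref{eq:kkt} by $s\mu_i$ and concerns only coordinates larger than $1/4$. The gradient of $J$ is Lipschitz on $[0,1]^V$. So if (I1) failed, lowering one coordinate would improve the objective by at least $2^{-\mathrm{poly}}$, where the polynomial is in the input size and does not depend on $\delta$. Thus $\delta$ and the mesh can be taken of size $2^{-\mathrm{poly}}$. Computing Gram factorizations, powers and test functions to such precision changes only the implicit constants.
\end{proof}

\section{Limits of approximation}\label{sec:hard}

For $p=2$ the spectrum can be computed to any precision. We first show that for $p>2$ some constant loss is unavoidable. The reduction adapts the one of Bhaskara and Vijayaraghavan for matrix $p$-norms \cite{BV}.

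\begin{theorem}\label{thm:apx}
For each rational $p>2$ there is $\epsilon_p>0$ such that it is NP-hard to approximate $\lambda_n$ within a factor $1+\epsilon_p$.
\end{theorem}
\begin{proof}
For a cubic graph $\Gamma$, let $\mathrm{mc}(\Gamma)$ be the largest fraction of its edges in a cut. It is NP-hard to approximate $\mathrm{mc}(\Gamma)$ within some fixed additive error \cite{BK}.

Fix small rationals $\delta,\rho>0$. Add to $\Gamma$ two vertices of weight $1$, joined by an edge of weight $1$. Give each old vertex the weight $\delta/|V(\Gamma)|$, and join it to both new vertices by edges of that same weight. Give each old edge the weight $\delta\rho/|E(\Gamma)|$. Take $\Omega=V$. If $u$ has values $a,b$ on the new vertices and $x$ on the old ones, then
\[
J(u)-2^{p-1}\|u\|_p^p=\big[\,|a-b|^p-2^{p-1}(|a|^p+|b|^p)\,\big]+\delta\Psi(a,b,x),
\]
where
\[
\Psi(a,b,x)=\avg_i\big(|x_i-a|^p+|x_i-b|^p-2^{p-1}|x_i|^p\big)+\rho\avg_{ij\in E(\Gamma)}|x_i-x_j|^p .
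\]
The square bracket is nonpositive and vanishes only for $b=-a$. Since $2^{p-1}>2$ and $\Gamma$ is regular, for small $\rho$ we have $\Psi\le C(|a|^p+|b|^p)-c\avg_i|x_i|^p$, with $c,C>0$ depending only on $p$.

The value $\lambda_n=\max r$ exceeds $2^{p-1}$, as one sees by taking $a=1$, $b=-1$ and $x_i=1$. So a maximizer has $(a,b)\ne0$, and we normalize it by $|a|^p+|b|^p=2$. Then $\avg_i|x_i|^p=O(1)$ and the square bracket is $O(\delta)$. Up to sign, $(a,b)$ therefore tends to $(1,-1)$ as $\delta\to0$. Hence, uniformly in $\Gamma$,
\[
\frac{2(\lambda_n-2^{p-1})}{\delta}\longrightarrow\max_x\Psi(1,-1,x)\qquad(\delta\to0).
\]
Now $\Psi(1,-1,x)=2^{p-1}-\avg_ig(x_i)+\rho\avg_{ij}|x_i-x_j|^p$, where
\[
g(t)=2^{p-1}(1+|t|^p)-|t-1|^p-|t+1|^p.
\]
By Clarkson's inequality $g\ge0$, with equality only at $\pm1$, and $g$ grows like $|t|^p$. A maximizing $x$ has $\avg_ig(x_i)=O(\rho)$. Its distance in $p$-th mean from a sign vector thus tends to zero with $\rho$. Again uniformly in $\Gamma$,
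\[
\frac{\max_x\Psi(1,-1,x)-2^{p-1}}{\rho}\longrightarrow2^p\,\mathrm{mc}(\Gamma)\qquad(\rho\to0).
\]
Choosing $\rho$, then $\delta$, then $\epsilon_p$ small enough proves the theorem.
\end{proof}

We now turn to the restriction $p\ge2$. Let $\Omega=V$. Call a nonconstant $u$ an \emph{$A$-approximate second eigenvector} if $J(u)\le A\lambda_2\min_c\|u-c\|_p^p$.

For $p\ge2$ such a vector, with $A\lesssim1$, can be found in polynomial time. Indeed, Proposition \ref{pro:linear} applied to the functions of mean zero gives $\beta(V)\lesssim\lambda_2$. For a connected graph we can then use Lemma \ref{lem:test} with $\beta(V)<s\le2\beta(V)$, and the disconnected case is trivial.

For $p=1$, the value $\lambda_2$ is the Cheeger constant, and constant-factor NP-hardness has been announced in \cite{OAI}. The next result covers all $p<2$. It is conditional, and it concerns finding a vector rather than estimating the value.

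\begin{theorem}\label{thm:sse}
Assume the Small-Set Expansion Hypothesis \cite{RS} and $\mathrm P\ne\mathrm{NP}$. For rational $1\le p<2$ and any constant $A$, no polynomial-time algorithm finds an $A$-approximate second eigenvector of every weighted graph.
\end{theorem}
\begin{proof}
We use a result of Raghavendra, Steurer and Tulsiani \cite[Theorem 3.5 and Corollary 3.6]{RST}. Consider graphs in which $\mu$ is the weighted degree and $\mu(V)=1$, and write $w(\partial S)$ for the weight of the cut defined by $S$. Under the hypothesis, there is $c>0$ such that for arbitrarily small $\epsilon$ it is NP-hard to distinguish the following cases:
\begin{itemize}
\item[(a)] some $S$ with $\mu(S)=1/2$ has $w(\partial S)\le\epsilon$;
\item[(b)] every $S$ with $1/10<\mu(S)<9/10$ has $w(\partial S)\ge c\sqrt\epsilon$.
\end{itemize}
Suppose that the algorithm exists. Below, $C$ denotes constants depending on $p$ and $A$.

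In case (a), every induced subgraph on a set $B$ with $\mu(B)\ge3/4$ has $\lambda_2\le C\epsilon$, by Lemma \ref{lem:join} applied to the indicators of $B\cap S$ and $B\setminus S$. The algorithm and Lemma \ref{lem:plateau} then give $\xi:B\to[0,1]$ with
\[
0<\mu\{\xi=1\}\le\tfrac12,\qquad \mu(\supp\xi)\le1.01\,\mu\{\xi=1\},\qquad J_B(\xi)\le C\epsilon\,\mu\{\xi=1\}.
\]
Start with $B=V$, remove $\{\xi=1\}$ from $B$, and repeat while $\mu(B)\ge3/4$. Let $\zeta$ be the maximum of all the functions $\xi$, each extended by zero. Then $\mu\{\zeta=1\}>1/4$ and $\mu(\supp\zeta)\le1.01\cdot\frac34<0.9$.

If $\zeta_i>\zeta_j$, then $j$ was never removed. In a round where $\xi_i=\zeta_i$, both vertices therefore lie in $B$, and $\zeta_i-\zeta_j\le\xi_i-\xi_j$. Summing over edges gives $J(\zeta)\le C\epsilon$. By the coarea formula and H\"older's inequality, some set $\{\zeta>t\}$ with $0\le t<1$ has cut weight at most $(C\epsilon)^{1/p}$. Since $p<2$, this is less than $c\sqrt\epsilon$ for small $\epsilon$. So in case (a) we find in polynomial time a set that cannot exist in case (b).
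\end{proof}

\section{Example applications}\label{sec:app}

\subsection{A max-min principle}

For $p=2$, eigenvalues are bounded from below by imposing $k-1$ linear constraints. Theorem \ref{thm:main} shows that, up to a constant, the same method gives the right answer for all $p\ge2$, provided the constraints are imposed on $|u|^{p/2-1}u$.

\begin{corollary}
With $Z$ ranging over the subspaces of $\R^\Omega$ of codimension $k-1$,
\[
\lambda_k\approx\sup_Z\ \min\big\{r(u):\ u\ne0,\ |u|^{p/2-1}u\in Z\big\}.
\]
\end{corollary}
\begin{proof}
The right side is at most $\lambda_k$ by the definition of the genus. For the converse, let $\ell$ attain $\Lambda_k$, and let $Z$ be the orthogonal complement of the first $k-1$ eigenvectors of $H_\ell$. As in Proposition \ref{pro:linear}, the minimum is then $\gtrsim\Lambda_k\gtrsim\lambda_k$.
\end{proof}

When $\mu$ is the weighted degree, the constant choice $\ell^2=\lambda_k^{(2)}/2$ gives $\Lambda_k\ge(\lambda_k^{(2)}/2)^{p/2}$, which is the extrapolation bound recalled in the introduction. Letting $\ell$ vary from edge to edge is therefore enough to make that bound sharp, up to a constant, on every graph.

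\subsection{Euclidean domains}

Since the constants do not depend on the graph, they survive discretization. For a nonempty bounded open set $O\subset\R^m$, define $\lambda_k(O)$ and $\lambda_k^S(O)$ as in Section \ref{sec:spec}, using the quotient $\int|\nabla u|^p/\int|u|^p$ on $W_0^{1,p}(O)$.

\begin{corollary}
For all $O$ and $k$, we have $\lambda_k(O)\le\lambda_k^S(O)\lesssim m^{p/2-1}\lambda_k(O)$.
\end{corollary}
\begin{proof}
Take a large finite part of the grid $h\mathbb Z^m$, with $\mu_i=h^m$ and $w_{ij}=h^{m-p}$. Let $\Omega_h$ consist of the grid points at distance more than $h\sqrt m$ from $\R^m\setminus O$.

By a symmetrized Schauder projection, a compact symmetric subset of $W_0^{1,p}(O)\setminus\{0\}$ can be moved into a finite-dimensional subspace of $C_c^\infty(O)$ by an odd continuous map arbitrarily close to the identity. Restrict the resulting functions to the grid. Neither step decreases the genus, and $\sum_j|\partial_ju|^p\le|\nabla u|^p$. Hence $\limsup_{h\to0}\lambda_k(\Omega_h)\le\lambda_k(O)$.

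Conversely, the multilinear interpolant $Iu$ of $u\in\R^{\Omega_h}$ lies in $W_0^{1,p}(O)$. Jensen's inequality and a comparison with the piecewise constant extension give
\[
\int|\nabla Iu|^p\le m^{p/2-1}J(u),\qquad \|Iu\|_{L^p}\ge\|u\|_p-C(m)\,h\,J(u)^{1/p}.
\]
By Theorem \ref{thm:main}, $\lambda_k^S(\Omega_h)\lesssim\lambda_k(\Omega_h)$, which stays bounded as $h\to0$. Interpolating nearly optimal families therefore gives $\lambda_k^S(O)\le m^{p/2-1}\liminf_{h\to0}\lambda_k^S(\Omega_h)$, and the claim follows.
\end{proof}

\end{document}
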